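\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\err}{\operatorname{err}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\Bad}{\mathit{Bad}}

\title{Exact Euclidean Transportation in the Plane\\ in Subquadratic, Strongly Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given $n$ red and blue points in the plane, with a supply at each red point and a demand at each blue point. The transportation problem asks how to meet the demands at the least total Euclidean cost. We give a Las Vegas algorithm that finds an optimal solution in $O(n^{1.99})$ expected time. Coordinates, supplies and demands are arbitrary real numbers, and the bound does not depend on them. The best previous bound of this kind was $O(n^2\operatorname{polylog} n)$, due to Agarwal, Fox, Panigrahi, Varadarajan and Xiao.
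\end{abstract}

\section{Introduction}

Let $R,B\subset\mathbb R^2$ be sets of red and blue points, $n$ in total, and write $|pq|$ for the Euclidean distance. Let $\mu:R\cup B\to\mathbb R$ be positive on $R$ and negative on $B$, with sum zero. A \emph{transportation map} assigns nonnegative amounts to the pairs of $R\times B$, so that each $r\in R$ sends $\mu(r)$ and each $b\in B$ receives $-\mu(b)$. One unit on the pair $(r,b)$ costs $|rb|$. The \emph{transportation problem} is to find a map of minimum cost. We work on a randomized real RAM with square roots and without a floor function. As in \cite{AFPVX}, an algorithm is \emph{strongly polynomial} if its number of operations is bounded by a polynomial in $n$ alone.

Orlin's minimum cost flow algorithm \cite{Orlin} solves the problem in $\tO(n^3)$ time.\footnote{$\tO(\cdot)$ hides polylogarithmic factors, and $O^*(\cdot)$ hides a factor $n^{\alpha}$ for an arbitrarily small constant $\alpha>0$. We assume throughout that $n$ exceeds a large constant.} For integer supplies bounded by $U$, Atkinson and Vaidya \cite{AV} obtained $\tO(n^{2.5}\log U)$, and dynamic nearest neighbor structures \cite{AES,KMRSS} reduced this to $\tO(n^2\log U)$. Agarwal, Fox, Panigrahi, Varadarajan and Xiao \cite{AFPVX} removed the dependence on $U$. To our knowledge, their $\tO(n^2)$ bound is still the best one for general inputs.

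Faster exact algorithms are known under extra assumptions: when one color class is small \cite{ACX}, for unit supplies on random points \cite{GRS}, and for matching problems on a bounded integer grid \cite{Shar,PO}. A $(1+\eps)$-approximation can be found in near-linear time, with a polynomial dependence on $1/\eps$ \cite{KNP,FL}. Minimum cost flow now takes almost-linear or near-linear time in the number of arcs \cite{CKLPPS,det,near}. These flow algorithms are only weakly polynomial (see \cite{DOSV} for recent strongly polynomial work on maximum flow), and our graph has $\Theta(n^2)$ arcs.

\paragraph{Our results}
We compute an optimal transportation map in $O^*(n^{2-1/96})=O(n^{1.99})$ expected time, with no assumption on the coordinates, the spread or the supplies (Theorem~\ref{thm:main} in Section~\ref{sec:exact}).

The algorithm improves an approximate dual solution until it is exact. The difficulty is that the supplies can span $\Theta(n)$ scales, and independently so can the cost differences that decide the optimum. Section~\ref{sec:flow} handles all supply scales at a single cost scale, in a sparse graph. Section~\ref{sec:sparse} builds such graphs from the geometry, and Section~\ref{sec:refine} uses them to advance by one cost scale. Doing this for every scale would take quadratic time. In Section~\ref{sec:exact} we therefore predict a small set of points at which the next many scales will be decided, and solve the problem exactly on that set. A planar separator argument shows that the prediction rarely fails.

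The natural goal is a strongly polynomial bound of $n^{1+o(1)}$, and we do not reach it. We also treat only the Euclidean metric, whereas \cite{AFPVX} covers every $L_p$ metric.

\section{Flows with Real Supplies}\label{sec:flow}

This section proves the following tool. We use the $\ell_1$ interior point framework of \cite{CKLPPS,BLS}, contract arcs with large flow as in the strong connectivity algorithm of \cite{CKLMP}, and schedule the supplies as in \cite{Orlin}.

\begin{lemma}\label{lem:flow}
Let $G$ be a strongly connected digraph with $m$ uncapacitated arcs and nonnegative integer costs $c_e\le m^{O(1)}$. Let the supplies be lexicographically ordered vectors of $O(1)$ reals, with sum zero. For any constant $\alpha>0$, optimal potentials and a basic optimal flow can be computed in $O(m^{1+\alpha})$ expected time.
\end{lemma}

\subsection{Preliminaries}

The \emph{slack} of an arc $e=(u,v)$ under a potential $y$ is $s_y(e)=c_e-y(u)+y(v)$. The potential is \emph{feasible} if no slack is negative, and an arc is \emph{tight} if its slack is zero. Append to the supplies a last coordinate that sums to zero and equals $1$ at all vertices but one. Now no nonempty proper subset is balanced. So every flow has connected support, and the optimal potential $y^*$ is unique up to a constant. Its slacks $\sigma_e$ are integers.

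It suffices to find $y^*$, by an isolation argument as in \cite{MVV}. Multiply the costs by $m^5$ and add independent random integers from $[1,m^3]$. If $e$ is tight but unused by some optimal flow, then for every larger $c_e$ the same flow and potential are optimal and $e$ is not tight. So for fixed other costs this happens for at most one value of $c_e$. With probability at least $1-m^{-2}$ the tight arcs therefore form a spanning tree, which determines the flow. Otherwise we repeat.

Some arcs will be \emph{frozen}, meaning known to be tight under $y^*$. Their components are the \emph{supervertices}. We make all degrees at most $3$ by replacing each vertex with a path of zero-cost arcs, frozen from the start.

Each arc stores a length $\tilde\ell_e>0$ in a polynomial range and a gradient $g_e$. Write $\|f\|=\sum_e\tilde\ell_e|f_e|$. We use two deterministic structures from \cite{CKLMP}, which build on \cite{KMP}. Both take $m^{1+o(1)}$ time to initialize and $m^{o(1)}$ amortized time per operation, including a change of one $\tilde\ell_e$ and $g_e$. Below, $\gamma=m^{o(1)}$.

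\begin{description}
\item[(D1) Minimum-ratio cycles.] Fix $\kappa,\eta,\beta=m^{-o(1)}$. A call either certifies that $g^\top\Delta\ge-\kappa\|\Delta\|$ for all circulations $\Delta$, or adds to a stored flow a circulation with $g^\top\Delta=-\kappa\beta/\gamma$ and $\|\Delta\|\le\beta$. This flow is kept in dynamic trees and can be read on any arc. An arc is reported once its flow has changed by $\eta/\tilde\ell_e$, and $z$ cycles cause at most $\gamma z\beta/\eta$ reports.
\item[(D2) A flat forest.] The nodes and edges of a forest $F$ are copies of the vertices and (undirected) arcs of $G$, each copied at most $\gamma$ times. Any two vertices have copies whose distance in $F$ is at most $\gamma$ times their distance in $G$. Any $z$ length changes cause at most $\gamma(m+z)$ changes to $F$. (Take the low-diameter trees of the dynamic neighborhood covers at all $O(\log m)$ distance scales.)
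\end{description}

\subsection{The algorithm}

Fix a constant $J>1/\alpha$. Let $\Gamma=(\gamma\log^2m)^{J+1}$, $\kappa=\Gamma^{-3}$, $\eta=\Gamma^{-6}$, $\beta=\Gamma^{-10}$ and $X=m^3$. Let $S=m^{O(1)}$ bound all slacks and potential differences of feasible potentials. Let $\zeta$ and $\ell_0$ be sufficiently small inverse polynomials. Define $\psi(x)=\ln(2X/x)$ for $x\ge1/(4S)$, continue it to the left by its tangent, and put $\ell=-\psi'$.

We maintain arc values $x_e$, initially $1/(4S)$. To \emph{update} an unfrozen arc, we store $\tilde\ell_e=\ell(x_e)$ and $g_e=c_e-\tilde\ell_e$. If $x_e\ge X$, we freeze it instead. Frozen arcs have $\tilde\ell_e=\ell_0$ and $g_e=c_e$. To \emph{center}, we call (D1) and update the reported arcs until we get a certificate.

\paragraph{Phases}
We process the coordinates of the supplies in order. Let $a$ be the current one. It is finished when $a(Z)=0$ for all supervertices $Z$. For a multiplier $\lambda$, call $Z$ \emph{active} if $\lambda|a(Z)|\ge\zeta$. At the start of a coordinate, and whenever a phase would have no active supervertex, we reset $\lambda$ so that $\max_Z\lambda|a(Z)|=\zeta$.

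In a \emph{phase} with $k$ active supervertices, let the vector $d$ place $\lambda a(Z)$ on one vertex of each active $Z$, with one entry corrected to make the sum zero. Time runs from $0$ to $1$, and $x$ changes at a rate that routes $d$. Afterwards $\lambda$ is doubled. When the last coordinate is finished there is one supervertex, and the frozen arcs determine $y^*$.

\paragraph{Routing $d$}
The rate is the image in $G$ of a sum of flows $f_1,\dots,f_J$ in $F$, called \emph{plans}. Put $k_j=\lceil k^{1-j/J}\rceil$. An \emph{epoch} of level $j$ starts in a centered state, as follows.

Let $d'$ be the part of $d$ not routed by $f_1,\dots,f_{j-1}$. Compress $F$ to the paths between the copies of the support of $d'$, and identify copies of the same vertex. Let $f_j$ route $d'$ in this graph within a factor $2$ of the minimum length. (Round $d'$ to polynomial precision, apply \cite{det}, and route the rounding error on a spanning tree.) The \emph{weight} $w$ of the epoch is the length of this flow. Now set $f_j$ to zero on the edges that contribute more than $w/k_j$ to it; there are fewer than $k_j$ of them.

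Whenever an edge is deleted from $F$, all plans are set to zero on it. Updating an arc deletes and reinserts its copies. The epoch ends when
\begin{enumerate}
\item it has lasted $\beta k_j/w$, in which case it is \emph{full}; or
\item $k_j$ edges have been deleted since it began; or
\item the epoch of level $j-1$, or the phase, ends.
\end{enumerate}
Since $k_J=1$, the plans route exactly $d$ whenever time advances.

The flow sent by a plan is recorded in dynamic trees when its epoch ends, or on a single edge when that edge is deleted. We update $e$ once the absolute flow recorded since its last update exceeds $\eta/\tilde\ell_e$, either on one copy or on its deleted copies together. Whenever epochs end, we stop time, and record, update and center until nothing is pending. We then start the new epochs in order of level.

A plan leaves at most $\beta/\tilde\ell_e$ unrecorded on an edge. Hence at all times
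\begin{equation}\label{eq:stale}
\ell(x_e)=(1\pm O(\gamma\eta))\,\tilde\ell_e\qquad\text{for every unfrozen $e$.}
\end{equation}
A flow in a forest is determined by its divergence, so we store only that. The value of a plan on an edge is a subtree sum, and recording it takes one path addition per compressed path. The support of $d'$ has size $O(k_{j-1})$. So an epoch costs $k_{j-1}m^{o(1)}$ time, plus $m^{o(1)}$ per deletion.

\subsection{Analysis}

Let $\Phi=\sum(\sigma_ex_e+\psi(x_e))$, summed over the unfrozen arcs. Initially $\Phi=O(m\log m)$. Each term is nonnegative, since $x_e\le2X$ by \eqref{eq:stale}, and it is at least $|x_e|$ if $x_e<0$. We assume inductively that $\Phi<X$ so far. Then only arcs with $\sigma_e=0$ are frozen, and unfrozen arcs have $|x_e|\le2X$.

During a phase, the net flow out of each resulting supervertex $Z$ changes by $d(Z)$. So $\lambda|a(Z)|=O(mX)$ at the start of every phase, and each supervertex is active for $O(\log m)$ phases. Thus $\sum k=O(m\log m)$ over all phases.

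\begin{lemma}\label{lem:center}
In a centered state there is a feasible $y$, tight on the frozen arcs, with $s_y(e)=(1\pm3\kappa)\ell(x_e)$ on the others. If $L$ is the least $\|f\|$ of a flow routing $d$, then $d^\top(y^*-y)+m^{-2}\ge L/2$.
\end{lemma}
\begin{proof}
By duality, the certificate of (D1) gives a $y$ with $|g_e-y(u)+y(v)|\le\kappa\tilde\ell_e$ for all $e=(u,v)$. Changing $y$ by at most $m\ell_0$ makes the frozen arcs tight. With \eqref{eq:stale} this gives the first claim.

Earlier coordinates vanish on each supervertex. So $y^*$ maximizes $a^\top y$ among the feasible potentials that are tight on the frozen arcs. These include $y+h$ whenever $h$ is constant on supervertices and $|h(u)-h(v)|\le s_y(e)$ on every arc. The maximum of $\lambda a^\top h$ is the cheapest undirected routing of $\lambda a$ under the lengths $s_y$. Passing to $d$ and $\tilde\ell$ loses a factor $1+O(\kappa)$ and a term that is negligible by the choice of $\zeta$ and $\ell_0$.
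\end{proof}

Let $W_j$ be the sum of $\beta k_j$ over all epochs of level $j$, and let $W=\sum_jW_j$. Let $M$ be $W$ plus $\beta$ times the number of cycles applied. Then $M$ bounds the total \emph{movement} $\int\|\mathrm dx\|$. There are $O(\gamma M/\eta)$ updates, and therefore $O((m+\kappa M)/\beta)$ deletions.

Every $f$ routing $d$ satisfies $\sum_e(\sigma_e-s_y(e))f_e=-d^\top(y^*-y)$. By Lemma~\ref{lem:center}, $\Phi$ therefore grows at rate at most $O(\kappa)\|f\|+m^{-2}$ while time advances. By \eqref{eq:stale}, each cycle lowers $\Phi$ by at least $\kappa\beta/(2\gamma)$. Hence
\begin{equation}\label{eq:M}
\Phi=O(m\log m+\kappa W),\qquad \kappa M=O(\gamma)(m\log m+\kappa W).
\end{equation}

Next compare a state $x$ at time $t$ with a later centered state $x'$ at time $t'$ of the same phase. Let $y'$ and $L'$ belong to $x'$. The same identity gives
\[
\Phi(x)-\Phi(x')\ge(t'-t)\,d^\top(y^*-y')+\sum_{e\text{ unfrozen in }x'}\bigl[s_{y'}(e)(x_e-x'_e)+\psi(x_e)-\psi(x'_e)\bigr].
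\]
Each bracket is convex in $x_e$, vanishes at $x'_e$ with slope $\pm O(\kappa)/x_e'$, and is minimized at $(1\pm O(\kappa))x'_e$. So it is at least $-O(\kappa)$ times the movement on $e$. Therefore
\begin{equation}\label{eq:back}
(t'-t)L'/2\le\Phi(x)-\Phi(x')+O(\kappa)\cdot(\text{movement from $x$ to $x'$})+(t'-t)m^{-2}.
\end{equation}

Call a full epoch \emph{paid} if the preceding epoch of its level and phase was full and lasted at least half as long. Full epochs last between $m^{-O(1)}$ and $1$, so any $\Theta(\log m)$ consecutive ones include a paid one.

The weight of an epoch is at most $2\gamma$ times the sum of $L$ and the current weights of the levels $i<j$. For a paid epoch, multiply this by its duration to bound $\beta k_j$. Bound the term with $L$ by applying \eqref{eq:back} to the preceding epoch. The right sides of \eqref{eq:back} are nonnegative and telescope, so the paid epochs contribute $O(\gamma)(m\log m+\kappa M+\sum_{i<j}W_i)$ to $W_j$. The epochs that are not full contribute $O(m+\kappa M)+W_{j-1}+\beta\sum k$, where $W_0=0$. Altogether
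\[
W_j=O(\gamma\log m)\Bigl(m\log m+\kappa M+\sum_{i<j}W_i\Bigr).
\]
With \eqref{eq:M} this gives $W\le\Gamma(m+\kappa W)$, so $W\le2\Gamma m$. Thus $\Phi=O(m\log m)$, which completes the induction, and $M=m^{1+o(1)}$. Since $k_{j-1}=O(m^{1/J}k_j)$, all epochs together cost $m^{1+1/J+o(1)}$. This proves Lemma~\ref{lem:flow}.

\section{Sparse Networks for Nearly Tight Pairs}\label{sec:sparse}

\subsection{Potentials and their error}

We return to the plane. We merge coincident points, cancelling supply against demand, and rotate so that the $x$-coordinates are distinct. We add an infinitesimal coordinate to $\mu$ as before, so that $\mu(S)\ne0$ for every nonempty proper subset $S$. It is dropped from the final map.

A \emph{pair} is an element of $R\times B$, and its slack is $s_y(r,b)=|rb|-y(r)+y(b)$. Fix an optimal map whose support $T^*$ is a spanning tree. Let $y^*$ be the optimal potential and put $\sigma=s_{y^*}\ge0$. Define
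\[
\err(y)=\max(y^*-y)-\min(y^*-y),
\]
so that $|s_y-\sigma|\le\err(y)$. A \emph{gap} of $y$ is an interval between consecutive values of $z=y^*-y$. Its \emph{top} is the set of points above it. The identity $s_y(r,b)=\sigma(r,b)+z(r)-z(b)$ gives the following.

\begin{lemma}\label{lem:gap}
Let $S$ be the top of a gap of length $h$. Every pair from $S$ to its complement has slack at least $h$, and if $\mu(S)>0$ then every map uses such a pair. If $\mu(S)<0$, the gap lies in $[z(r),z(b)]$ for some $(r,b)\in T^*$, and this interval has length $-s_y(r,b)$.
\end{lemma}

Finding the partner of least slack for a point is an additively weighted nearest neighbor query. Such queries, and the pair of least slack, can be maintained under insertions and deletions in $\tO(1)$ expected amortized time \cite{KMRSS}. For a static set, the partner of greatest slack is found equally fast \cite{Rapp}.

\subsection{Stars and portals}

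A \emph{star} $(p,R',B')$ is a point $p\in\mathbb R^2$ with arcs from $R'\subseteq R$ and arcs to $B'\subseteq B$. It has \emph{size} $|R'|+|B'|$, and it \emph{covers} each $(r,b)\in R'\times B'$ with \emph{detour} $|rp|+|pb|-|rb|$. We use a standard fact, obtained by splitting at medians. Given $m$ red and blue points with real keys, the pairs whose red key is at most their blue key can be divided into products of total size $O(m\log m)$.

The next proof connects points through directed paths, in the manner of Thorup \cite{Thorup}.

\begin{lemma}\label{lem:stars}
Given a feasible $y$ and $\tau\ge0$, we can compute in $\tO(n)$ time stars of total size $\tO(n)$ that cover every pair of slack at most $\tau$. Whenever one of them covers a pair, the slack plus the detour is at most $3\tau$.
\end{lemma}
\begin{proof}
After recursive splitting at the median $x$-coordinate, we may assume that a vertical line $\Lambda$ separates $R$ from $B$. For $q\in\Lambda$ put $f_r(q)=|rq|-y(r)$. Let $I_r$ be the set of $q\in\Lambda$, within the bounding box, such that $f_r(q)\le f_{r'}(q)+\tau$ for all $r'$ at least as far from $\Lambda$ as $r$. Define $I_b$ likewise from $|qb|+y(b)$. By feasibility, if $s_y(r,b)\le\tau$ then the segment $rb$ crosses $\Lambda$ in $I_r\cap I_b$.

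Suppose $r'$ is at least as far from $\Lambda$ as $r$, and $q$ lies between $q_1,q_2\in\Lambda$. Then
\begin{equation}\label{eq:cross}
\text{the segment $r'q$ meets $rq_1$ or $rq_2$.}
\end{equation}
If it meets $rq_i$, the triangle inequality gives $f_r(q)-f_{r'}(q)\le f_r(q_i)-f_{r'}(q_i)$. So each $r'$ confines $I_r$ to an interval, and $I_r$ is an interval. To compute it, split the farther points into $O(\log n)$ canonical sets. Two functions $f_{r'}$ agree at most twice, so the lower envelope of each set has linear size. Binary search on it finds the endpoints, since a violated $r'$ tells us on which side to continue.

Store all the intervals in a segment tree. A pair of slack at most $\tau$ has its points stored at two nested nodes that contain its crossing point. By symmetry, let $r$ be stored at the higher node $v$. Group the red points stored at $v$ with the blue points stored in its subtree. These groups have total size $\tO(n)$. Let $r_0$ be the red point of the group nearest to $\Lambda$, and let $q_1,q_2\in I_{r_0}$ be the ends of the range of $v$. By \eqref{eq:cross}, $rb$ meets a segment $r_0q_i$.

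Parametrize this segment by arc length as $p(t)$, with $p(0)=r_0$, and put
\[
\varphi_r(t)=|r\,p(t)|-y(r)+y(r_0)-t,\qquad \varphi_b(t)=|p(t)\,b|+y(b)-y(r_0)+t .
\]
Their sum is the slack plus the detour through $p(t)$. The function $\varphi_r$ is nonincreasing and ends at $f_r(q_i)-f_{r_0}(q_i)\ge-\tau$. The function $\varphi_b$ is nondecreasing and starts at $s_y(r_0,b)\ge0$. Where $rb$ meets the segment the sum is at most $\tau$, so there $\varphi_r\le\tau$ and $\varphi_b\le2\tau$.

Give $r$ the key $\min\{t:\varphi_r(t)\le\tau\}$ and $b$ the key $\max\{t:\varphi_b(t)\le2\tau\}$, omitting points without a key. Divide the pairs into products. Each product becomes a star at $p(t)$, for a $t$ separating its keys.
\end{proof}

For a point $v$, let $m_\tau(v)$ be the greatest slack of a covered pair containing $v$, or $-\infty$ if there is none. It is at most $3\tau$, and it is at least every slack of $v$ that is at most $\tau$. Farthest neighbor queries in each star give all these values in $\tO(n)$ time.

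We now reduce the detours. As in Euclidean Steiner spanners \cite{LS}, the cost is only the square root of the precision.

\begin{lemma}\label{lem:portals}
Given a feasible $y$, $\tau>0$ and $1\le K\le n^{O(1)}$, we can compute in $\tO(n\sqrt K)$ time stars that cover every pair of slack at most $\tau$ with detour at most $\tau/K$.
\end{lemma}
\begin{proof}
It suffices to achieve detour $O(\tau/K)$. Take a star $(p,R',B')$ from Lemma~\ref{lem:stars}. Its detours are at most $3\tau$. After dividing it into products by distance to $p$, we may assume by symmetry that $D=\max_{R'}|rp|\le\min_{B'}|pb|$. We replace $p$ by new centers, called portals. If a point of $rb$ is at distance $\Omega(L)$ from both ends and within $h$ of a portal, the detour through that portal is $O(h^2/L)$. Let $C$ be a large constant.

Suppose $D\ge C\tau$. If the path $r,p,b$ turns by an angle $\phi$, the law of cosines shows that its detour is at least $\min(|rp|,|pb|)\,\phi^2/\pi^2$. Put $p$ at the origin and the farthest red point at $(-D,0)$. The direction from $p$ to each $b$ is then within $O(\sqrt{\tau/D})$ of the positive $x$-axis. So the direction from each $r$ to $p$ is within $O(\sqrt{\tau/|rp|})$ of it. Thus the red points have $x\le D/4$ and height $O(\sqrt{\tau D})$, and the blue points have $x\ge3D/4$. Every segment $rb$ crosses the line $x=D/2$ at height $O(\sqrt{\tau D})$. We place $O(\sqrt K)$ portals there, spaced $\sqrt{\tau D/K}$ apart and joined to all of $R'\cup B'$.

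Suppose $D<C\tau$. Take a grid of side $L$ for each $L=2^i\tau/K$, $i\ge0$, up to the first $L\ge\tau$. Around the center of each cell with red points, space $\lceil\sqrt K\rceil$ portals evenly on a circle of radius $2L$. Join them to the red points of the cell and to the blue points within $9L$ of the center. At the top level there are $O(1)$ such cells, and we join all blue points. A pair with $4L\le|rb|\le8L$, or with $|rb|\ge4L$ at the top level, crosses its circle at distance at least $L$ from both ends. Its detour is $O(L/K)$. A shorter pair may use any portal of the lowest level.
\end{proof}

\subsection{Estimating the error}

\begin{lemma}\label{lem:estimate}
Given any $y$, we can compute $\theta$ with $\err(y)\le\theta\le n^2\err(y)$ in $O^*(n)$ expected time. If $\theta=0$, we also obtain an optimal map.
\end{lemma}
\begin{proof}
Lower all red potentials by the least $\nu\ge0$ that makes $y$ feasible, and call the result $y'$. Then $\nu\le\err(y)$ and $|\err(y')-\err(y)|\le\nu$. Let $\tau^*$ be the least $\tau$ such that some map uses only pairs with $s_{y'}\le\tau$. By Lemma~\ref{lem:gap}, $\tau^*\le\err(y')\le n\tau^*$.

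To \emph{test} $\tau$, we ask whether $\mu$ can be routed on the stars of Lemma~\ref{lem:stars}. Lemma~\ref{lem:flow} decides this if we give the star arcs cost $0$ and add arcs of cost $1$ to and from a root. The test succeeds if $\tau\ge\tau^*$ and fails if $\tau<\tau^*/3$. If it succeeds for $\tau=0$, we return $\theta=\nu$. In that case, pairing the flow into and out of each star gives a map on tight pairs, which is optimal.

Otherwise let $h$ be the smallest successful value so far, initially an upper bound on all slacks. While the test of $h/100$ succeeds, we repeat the following. Binary search among the values $m_{h/10}(r)$ for the set $Q$ of red points whose value succeeds. Pick a random $r\in Q$ and binary search among all its slacks. When the loop stops, $h/100<\tau^*\le3h$, and we return $\theta=\nu+3nh$.

The loop stops once a value below $\tau^*$ succeeds. Until then, tests are exact comparisons with $\tau^*$. The set $Q$ is nonempty because $\tau^*\le h/10$ is a slack. The new $h$ is at most $a(r)\le3h/10$, where $a(r)$ is the least slack of $r$ that is at least $\tau^*$. Every $r'$ in the next set lies in $Q$ and has $a(r')<a(r)$. So $|Q|$ halves in expectation, and there are $O(\log n)$ iterations in expectation.
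\end{proof}

\section{Refining a Potential}\label{sec:refine}

Consider a sequence of potentials $y$ with bounds $\eps\ge\err(y)$, each bound at most a third of the previous one. A pair is \emph{live} if $s_y\le2\eps$. Pairs with $\sigma\le\eps$ are live, and live pairs have $\sigma\le3\eps$. So the live graph only shrinks, and it always contains $T^*$.

\subsection{Blocks}

Fix a parameter $\rho\ge\log^2n$. We maintain point sets called \emph{blocks}, starting from the single block $R\cup B$. A \emph{copy} is an occurrence of a point in a block. Its \emph{partners} are the copies of the other color in that block. We split blocks by ball growing \cite{Awer}.

\begin{lemma}\label{lem:blocks}
In $\tO(n)$ expected time per potential, we can maintain blocks such that every live pair lies in a block and the live graph on each block has diameter $O(\rho\log n)$. There are at most $2n$ copies at any time, and $\tO(n/\rho)$ splits in total.
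\end{lemma}
\begin{proof}
A \emph{split} of a block $P$ uses disjoint subsets $I\ne\emptyset$ and $\partial$ with $|\partial|\le|I|/\rho$ and $|I\cup\partial|\le|P|/2$, such that $I\cup\partial$ contains all live partners of $I$. It creates the block $I\cup\partial$ and shrinks $P$ to $P\setminus I$.

Grow a breadth-first ball from any point of $P$. If a layer enlarges it by a factor at most $1+1/\rho$ while it still has at most $|P|/2$ points, split it off with that layer as $\partial$, and start again. Otherwise it exceeds $|P|/2$ within $O(\rho\log n)$ layers. Within $O(\rho\log n)$ further layers, either nothing is left, or some layer is at most $1/\rho$ times the set beyond it. Split off that set with that layer, and process the new block recursively. Nearest neighbor queries and deletions perform each search in $\tO(1)$ time per point reached.

Let $2^\xi=1+1/\rho$. A split does not increase $\sum_P|P|^{1+\xi}$, since $|I\cup\partial|^{1+\xi}\le|I|\,|P|^\xi$. So there are at most $n^{1+\xi}=n+O(n\log n/\rho)$ copies. The incidence graph of points and blocks is connected, because of $T^*$, and its edges are the copies. Hence there are $O(n\log n/\rho)$ blocks.
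\end{proof}

A \emph{generation} of a block lasts until its size falls below half of its initial size, and then a new one begins. A newly created block also begins a generation. Copies in different generations count as different. The initial sizes of all generations sum to $O(n\log n)$.

\subsection{Reference potentials}

Let $D=O(\rho\log n)$ exceed all block diameters. In each block, choose a uniformly random \emph{center} $c$. Give each copy the weight $1+t\xi$, clipped to $[1/3,3/2]$, where $t=1/(20D\ln n)$. The integers $\xi$ are independent, with $\Pr[\xi=i]\propto(1-1/D)^{|i|}$. Compute a tree of lightest live paths from $c$. With weights on vertices, Dijkstra's algorithm needs to discover each copy only once, so this takes $\tO(n)$ time.

The \emph{reference} $u$ of the block is the potential that is tight on this tree and has $u(c)=0$. Write $s=s_u$ and $z(v)=y^*(v)-y^*(c)-u(v)$. Within the block,
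\begin{equation}\label{eq:z}
s(r,b)=\sigma(r,b)+z(r)-z(b),\qquad |z|\le3n\eps .
\end{equation}
A copy is \emph{$\delta$-bad} if its tree path has a pair with $\sigma>\delta$. Otherwise $|z(v)|\le n\delta$.

Let $\operatorname{dist}(c,v)$ be the weight of a lightest live path in the block, capped at $2D$. It is $2D$ if $c$ or $v$ has left the block or the generation is over. Let $\Psi(v)$ be its mean over the random weights and over all initial members $c$ of the generation. Then $\Psi(v)$ never decreases and lies in $[0,2D]$. Let $\Psi^\delta(v)$ be its value after deleting all pairs with $\sigma>\delta$. The next proof follows the perturbed-leader argument of \cite{KV}.

\begin{lemma}\label{lem:bad}
$\Pr[v\text{ is $\delta$-bad}]\le\tO(\rho)\,(\Psi^\delta(v)-\Psi(v))+O(n^{-9})$.
\end{lemma}
\begin{proof}
Fix $c$. With probability $1-O(n^{-9})$ all weights lie in $[1/2,3/2]$. Consider such an outcome in which the path $Q$ to $v$ is bad. The path is induced and has at most $3D$ vertices. Decrease $\xi$ by $1$ on $Q$. This changes the probability of the outcome by a constant factor.

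Any other path from $c$ to $v$ misses a vertex of $Q$ or has an extra vertex, so it is now heavier than $Q$ by at least $t$. In particular $Q$ can be recovered, and the map between outcomes is injective. In the new outcome, deleting the pairs with $\sigma>\delta$ raises $\operatorname{dist}(c,v)$ by at least $t$. So the original outcomes have total probability $O(1/t)$ times the expected rise. Now average over $c$, using that the block has at least half its initial size.
\end{proof}

\subsection{Advancing by one scale}

\begin{lemma}\label{lem:refine}
There is a procedure \textsc{Refine} that, given $y$ and $\eps\ge\err(y)$, returns a potential with error at most $\eps/n^{10}$. Suppose it is called $T$ times in expectation, with $\eps$ falling by a factor of at least $n^{10}$ between calls. Then the total expected time is $O^*(nT+n\sqrt{nT})$.
\end{lemma}
\begin{proof}
The procedure keeps its own blocks, with $\rho=\log^2n$, and draws new references in each call. Let $\delta=\eps/n^{16}$, and let $K_i$ be the number of $\delta$-bad copies in call $i$. No pair with $\sigma>\delta$ is live two calls later. So Lemma~\ref{lem:bad} telescopes to $\mathbb E\sum_iK_i=\tO(n+T)$. By Cauchy--Schwarz, it suffices to perform call $i$ in $O^*(n\sqrt{1+K_i})$ time.

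We guess a bound $K\ge K_i$ by doubling. We abandon a guess if a potential that should be feasible is not, and we check its final result with Lemma~\ref{lem:estimate}. Suppose the guess is correct. We change the references, keeping $|z|\le\theta$ on all copies and $|z|\le n\delta$ on those that are not bad. We start from $\theta=3n\eps$. Each repetition of the following steps halves $\theta$, and we stop after running them with $\theta\le\eps/n^{12}$.

\emph{Step 1: a sparse network.} In each block, take a maximal matching of pairs with $s<-2n\delta$. Each such pair has a bad endpoint. So the set $Y$ of points with a bad or matched copy has at most $3K$ elements. Temporarily lower the matched red copies by $2\theta$, raise the matched blue copies by $2\theta$, and lower all red copies by $2n\delta$. The reference is now feasible. Pairs of $T^*$ in the block have slack at most $7\theta$, and at most $4n\delta$ if they avoid $Y$.

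Apply Lemma~\ref{lem:portals} with $\tau=7\theta$ and precision $700K$, and Lemma~\ref{lem:stars} with $\tau=4n\delta$. The stars of all blocks form a network with $\tO(n\sqrt K)$ arcs. It covers each pair of $T^*$ with detour at most $\theta/(100K)$, and at most $12n\delta$ if the pair avoids $Y$.

\emph{Step 2: a flow.} Give each arc its Euclidean length. Lower $y$ by $\eps$ on $R$, and extend it to each star center by $y(p)=\max_{r\in R'}(y(r)-|rp|)$. All arc slacks are now nonnegative. Delete the arcs of slack above $n^2\eps$; this spares the paths covering $T^*$. Round the other slacks to multiples of $\delta$, add expensive arcs to and from a root, and apply Lemma~\ref{lem:flow}.

Adding the result to $y$ gives a potential $\tilde y$. Some map uses only pairs with $s_{\tilde y}\le2\delta$. On each pair of $T^*$, $-s_{\tilde y}$ is at most the detour plus $2\delta$. By Lemma~\ref{lem:gap}, every gap of $\tilde y$ has length $O(n\delta)$ or lies within $\theta/(100K)+2\delta$ of the value at a point of $Y$. So $\err(\tilde y)\le6\theta/100+O(n^2\delta)\le\theta/8$.

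\emph{Step 3: new references.} Replace $u(v)$ by $\tilde y(v)-\tilde y(c)$ wherever they differ by more than $\theta/4$. Only bad copies change, and now $|z|\le\theta/2$.

We return the last $\tilde y$. Its error is at most $\eps/n^{12}$, so it passes the check.
\end{proof}

\section{An Exact Algorithm}\label{sec:exact}

\begin{theorem}\label{thm:main}
For $n$ points in the Euclidean plane with arbitrary real coordinates and supplies, an optimal transportation map can be computed in $O^*(n^{2-1/96})$ expected time. The map is integral if the supplies are.
\end{theorem}

\subsection{A high-level description}

Let $\rho=\lceil n^{1/48}\rceil$ and $g=\rho^3$. We maintain blocks with parameter $\rho$, separately from those of \textsc{Refine}. The algorithm works in \emph{rounds}. A round begins with $y$ and $\eps\ge\err(y)$. For the first round we take $y=0$ and use Lemma~\ref{lem:estimate}.

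\begin{enumerate}
\item Update the blocks and draw new references.
\item Select $O(g^2)$ copies, the \emph{seeds}, at which the references look suspicious.
\item Grow balls of size $O(g^6)$ around each seed. The copies in them, other than block centers, are \emph{active}.
\item Solve exactly a contracted problem in which the inactive copies follow their references. Call the resulting potential $y'$.
\item Compute an estimate $\theta$ of $\err(y')$ by Lemma~\ref{lem:estimate}, and stop with an optimal map if $\theta=0$. Otherwise apply \textsc{Refine} to the better of $(y,\eps)$ and $(y',\theta)$. The next round has the bound $\eps'=\min(\eps,\theta)/n^{10}$.
\end{enumerate}

The output is always optimal. It comes from a basic flow, so it is integral for integral supplies. We now specify steps 2--4 and then count the rounds. From here on, slack means the reference slack $s$.

\subsection{Seeds and lists}

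Put $H=7n\eps$. By \eqref{eq:z}, partners with $\sigma\le6\eps$ have $s\le H$. We compute two numbers for each copy $v$, in $\tO(n)$ total time.

\begin{itemize}
\item $m(v)$ is a slack of $v$ (or $-\infty$) that is at most $5H$, and at least every slack of $v$ that is at most $H$. To get it, lower the red references by $6n\eps$ and use $m_{13n\eps}$.
\item $q(v)$ is the median, over $O(\log n)$ independent samples of rate $1/(4g)$, of the least slack from $v$ to a sampled partner. With probability $1-n^{-9}$, it is the $k$th smallest slack of $v$ for some $k\in[g,20g]$. Missing partners count as slack $\infty$.
\end{itemize}

Once in its generation, a copy may become \emph{listed}. We try to list the unlisted copies with $q(v)>H$, and those chosen by rule (S2) below in the previous round. The attempt succeeds if $v$ has at most $21g$ partners with $s\le H$. These partners form its permanent \emph{list}.

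Let $t(v)=\min(q(v),m(v))$. Over all blocks, the seeds are:
\begin{description}
\item[(S1)] the $g^2$ listed copies with the largest $t(v)$;
\item[(S2)] the $2g$ unlisted copies with the largest $t(v)$;
\item[(S3)] the endpoints of $g$ disjoint pairs of partners, chosen greedily by least slack;
\item[(S4)] the $g$ partners of least slack of each copy chosen in (S2) or (S3).
\end{description}
If a rule has too few candidates, it takes them all. Let $\delta_0$ be the maximum of $0$, the last values of $t$ in (S1) and (S2), and minus the last slack in (S3). Rules that ran out of candidates are ignored here. Every copy with $t(v)>\delta_0$ is chosen in (S1) or (S2). Every pair with $s<-\delta_0$ has an endpoint chosen in (S3).

\subsection{Growing the balls}

For each generation, the graph $L_R$ joins every listed red copy to the partners that were live when it was listed. The graph $L_B$ is defined symmetrically. Both only grow, and a listed copy is joined to all its later live partners. We describe the procedure for $L_R$, and run it separately for $L_B$.

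Each vertex has a \emph{length} $x_v$, initially $n^{-2}$. It is set to $1$ when the degree of $v$ exceeds $g^2$. The \emph{ball} of a seed consists of the vertices reached by paths of length less than $1/4$, endpoints included. While a seed's ball has more than $2g^6$ vertices, take the shortest path tree on the first $2g^6$ of them. Multiply each $x_w$ by $1+a_w$, where $a_w$ is the fraction of this tree in the subtree of $w$. Lengths are kept from round to round. This is online covering \cite{AAABN} applied to spreading constraints \cite{ENRS}.

The next lemma is where we use separators. Sharathkumar \cite{Shar} used the planarity of nearly tight pairs for grid points. Here such pairs may cross, but the listed ones cross rarely.

\begin{lemma}\label{lem:lengths}
Over all generations, the final lengths sum to $\tO(n/g)$, and there are $\tO(n/g)$ multiplication steps.
\end{lemma}
\begin{proof}
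Consider the final graph $L_R$ of a generation of initial size $N$. Remove its $O(N/g)$ vertices of degree above $g^2$. Suppose two remaining edges $rb$ and $r'b'$ intersect as segments, where $r$ was listed no later than $r'$, in a round with bound $\eps$. By the triangle inequality,
\[
\sigma(r,b')\le\sigma(r,b')+\sigma(r',b)\le\sigma(r,b)+\sigma(r',b')\le6\eps .
\]
So $b'$ is on the list of $r$, which leaves $O(g^3)$ choices for $r'b'$. Hence any subgraph on $N'$ vertices has $O(g^4N')$ intersecting pairs of edges.

Perturb the drawing slightly and turn the crossings into vertices of weight zero. Apply the planar separator theorem \cite{LT}, and replace each crossing in the separator by the endpoints of its two edges. This gives a balanced separator of size $O(g^2\sqrt{N'})$. By recursion, there is a set $X^*$ of $O(N/g)$ vertices, including those of high degree, whose removal leaves components of size at most $g^6$.

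In a multiplication step, at least half of the tree paths meet $X^*$, so $\sum_{w\in X^*}a_w\ge1/2$. Thus $\sum_{w\in X^*}\ln x_w$ grows by at least $1/4$. Lengths never exceed $1$, so there are $O(|X^*|\log n)$ steps. Each adds $\sum_wa_wx_w$ to the total length. This is the average length of a tree path, which is less than $1/4$.
\end{proof}

\subsection{The contracted problem}

There are $A=O(g^8)$ active copies. Delete them from the incidence graph of points and blocks. This leaves at most $A+1$ components, whose point sets we call \emph{clusters}. Along a spanning forest, shift the references of the blocks so that they agree at the shared points. This defines a potential $\hat y$ on all points.

Let $Q$ consist of the points with an active copy and, for each active copy, its inactive partner of least slack. Form a network on the clusters, with supplies summed. For every pair $(r,b)$ in $Q$, it has an arc of cost $s_{\hat y}(r,b)+\nu$ from the cluster of $r$ to that of $b$. Here $\nu\ge0$ is the least value that leaves no negative cycle.

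A pair of $T^*$ between different clusters has an active endpoint in any block that contains it. If its other endpoint is inactive, replace it by the inactive partner of least slack, which is in the same cluster. This gives a \emph{representative} arc for the pair, so the network has a feasible flow. Let $y'$ be $\hat y$ plus optimal cluster potentials.

Each arc cost is a Euclidean distance plus a weight at each endpoint. So a Bellman--Ford pass takes $\tO(A)$ time by nearest neighbor queries. Karp's algorithm \cite{Karp} finds $\nu$ and feasible starting potentials in $O(A)$ passes. Orlin's algorithm then needs $O(A\log A)$ shortest path computations. Each takes $\tO(A)$ time in the implementation of \cite[Section~4]{AFPVX}, with the clusters as initial supervertices. Step~4 therefore takes $\tO(n+A^2)=\tO(n)$ time.

\begin{lemma}\label{lem:local}
If all inactive copies have $|z|\le\Delta$, then $\err(y')\le5n^2\Delta$.
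\end{lemma}
\begin{proof}
On each cluster, $y^*-\hat y$ varies by at most $2n\Delta$. Using one of its values as the cluster's potential shows that $\nu\le4n\Delta$. By \eqref{eq:z}, a representative has $\sigma\le2\Delta$.

Suppose a gap of $y'$ is longer than $5n\Delta$. Its top $S$ is a union of clusters. If $\mu(S)>0$, the optimal flow uses an arc leaving $S$. That pair has $s_{y'}=-\nu\le0$, contrary to Lemma~\ref{lem:gap}. If $\mu(S)<0$, a pair of $T^*$ enters $S$, and so does its representative. The latter has $s_{y'}<2\Delta-5n\Delta<-\nu$, contrary to feasibility in the network.
\end{proof}

\subsection{Counting the rounds}

Consider a round that does not stop. Let $\delta=\theta/n^6\ge n^4\eps'$. Call a pair \emph{lasting} if $\sigma\le3\eps'$. Lasting pairs are live now, and every pair that is live in the next round is lasting. Let $\Bad$ be the set of $3\eps'$-bad copies. All other copies have $|z|\le3n\eps'$.

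\begin{lemma}\label{lem:cases}
At least one of the following holds.
\begin{enumerate}
\item[(i)] $|\Bad|\ge g$.
\item[(ii)] Some block is not connected by lasting pairs.
\item[(iii)] After step 3, $\Bad$ has total length at least $1/4$.
\item[(iv)] $\delta_0\ge\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose none holds. We show that every copy $v$ with $|z(v)|>3n\delta$ is active. Lemma~\ref{lem:local} then gives $\err(y')\le15\theta/n^3$, contradicting $\theta\le n^2\err(y')$. By symmetry let $z(v)>3n\delta$. Call a copy \emph{high} if $z>2\delta$; high copies are bad. Two facts follow from \eqref{eq:z} and $|\Bad|<g$.

(a) \emph{A high red copy $r$ has $q(r)>\delta$, and it is listed or chosen in (S2).} Its partners with $s\le\delta$ have $z>\delta$, so there are fewer than $g$ of them, and $q(r)>\delta$. If $m(r)>\delta$, then $t(r)>\delta_0$. Otherwise $q(r)>H$, and $r$ is listed.

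(b) \emph{If $(r,b)$ is lasting and $b$ is high, then $b$ is among the $g$ partners of $r$ of least slack.} Indeed, $s(r,b')\le s(r,b)$ implies $z(b')\ge z(b)-3\eps'>\delta$, so $b'$ is bad.

Follow a simple path of lasting pairs from $v$ to the center. Along a pair with $|s|\le\delta$, the value of $z$ changes by at most $2\delta$. Since $z$ vanishes at the center, we reach a first pair $(r,b)$ with $|s|>\delta$, and all copies visited until then are high.

If $s>\delta$, then $z(r)>z(b)$, so $r$ is high. Also $m(r)\ge s>\delta$, so $t(r)>\delta_0$ by (a), and $r$ is a seed. If $s<-\delta$, then $z(b)>z(r)$, so $b$ is high. One of $r,b$ is chosen in (S3), so $b$ is a seed by (b).

Thus a path of high copies joins $v$ to a seed. Cut it at the first seed. If one of its edges had an unlisted red endpoint, both endpoints would be seeds by (a) and (b). So the path lies in $L_R$. Its length is less than $1/4$, so $v$ is active.
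\end{proof}

Lemma~\ref{lem:cases} assumes that the values $q(v)$ have the stated ranks. We include this in the definition of a good round below.

\begin{lemma}\label{lem:rounds}
The expected number of rounds is $\tO(n/\rho)$.
\end{lemma}
\begin{proof}
Consider three weights on the copies, taken just before the references are drawn: $\omega_1=1$; the number $\omega_2(v)$ of lists containing $v$; and the sum $\omega_3(v)$ of its two lengths. They never decrease. Over all generations, their final totals are $\tO(n)$, $\tO(ng)$ and $\tO(n/g)$.

Call a round \emph{good} if all $q(v)$ have the stated ranks and, for each $\omega_i$ and all $\tau>0$,
\[
\omega_i(\text{$\tau$-bad copies})\le\tO(\rho)\sum_v\omega_i(v)\bigl(\Psi^\tau(v)-\Psi(v)\bigr)+1/100 .
\]
The left side is monotone in $\tau$. So it suffices to apply Lemma~\ref{lem:bad} and Markov's inequality at $O(\log n)$ thresholds, one for each dyadic range of its expectation above $1/n$. Hence each round is good with probability at least $1/2$, whatever the past. Taking $\tau=3\eps'$ and telescoping gives
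\begin{equation}\label{eq:budget}
\sum_{\text{good rounds}}\bigl(\omega_i(\Bad)-1/100\bigr)^+\le\tO(\rho^2)\cdot(\text{final total of }\omega_i).
\end{equation}
We count the good rounds in each case of Lemma~\ref{lem:cases}.

Case (i) occurs $\tO(\rho^2n/g)$ times by \eqref{eq:budget}. Case (ii) forces a split in the next round, so it occurs $\tO(n/\rho)$ times. In case (iii), either the round added $1/8$ to the total length or $\omega_3(\Bad)\ge1/8$. By Lemma~\ref{lem:lengths} and \eqref{eq:budget}, this occurs $\tO(\rho^2n/g)$ times.

It remains to count case (iv) with $|\Bad|<g$. Each pair with $s\le-\delta$ has a bad endpoint, so $\delta_0$ does not come from (S3).

Suppose it comes from (S2). At least $g$ of the chosen copies $v$ are not bad, and they have $q(v)\ge\delta$. A partner within the next round's threshold $H$ has $\sigma\le13n\eps'$, so now it is bad or has $s<\delta$. There are at most $21g$ such partners. So $v$ is listed in the next round, unless it has left the generation. This happens once per copy, and hence in $\tO(n/g)$ rounds.

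Suppose it comes from (S1). Each of the $g^2$ chosen copies $v$ has a partner $w$ with $\delta\le s\le5H$, and so $\sigma\le41n\eps$. If $v$ was listed in an earlier round, then $w$ is on its list. If in addition neither copy is bad, then $\sigma\ge\delta-6n\eps'>41n\eps'$. That list entry can then never play this role again, and we say it \emph{expires}. Therefore
\[
g^2\le g+\#\{\text{copies listed in this round}\}+\#\{\text{entries expiring}\}+\omega_2(\Bad).
\]
There are $\tO(ng)$ list entries in total. By \eqref{eq:budget}, this case occurs $\tO(\rho^2ng/g^2)$ times.

Since $g=\rho^3$, each count is $\tO(n/\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A ball search visits $O(g^6)$ vertices of degree at most $g^2$, so it takes $\tO(g^8)$ time. By Lemma~\ref{lem:lengths}, the multiplication steps cost $\tO(ng^7)=O(n^{3/2})$ in total. Building the lists costs $\tO(ng)$. Apart from these and from \textsc{Refine}, a round takes $O^*(n+g^{16})=O^*(n)$ expected time. By Lemmas~\ref{lem:refine} and~\ref{lem:rounds}, the total expected time is
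\[
O^*\bigl(n^2/\rho+n^2/\sqrt\rho\bigr)=O^*(n^{2-1/96}).\qedhere
\]
\end{proof}

\end{document}
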